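\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sH}{\mathrm{H}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\res}{\restriction}
\newcommand{\given}{\mathbin{|}}
\newcommand{\gen}[1]{\langle #1 \rangle}

\begin{document}

\title[The Keane--Smorodinsky theorem for Markov random fields]{The Keane--Smorodinsky theorem for Markov random fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

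\begin{abstract}
Keane and Smorodinsky proved that every mixing finite-state Markov chain is finitarily isomorphic to a Bernoulli shift. We prove a corresponding theorem for Markov random fields on $\Z^d$ and on other countable amenable groups. It applies whenever the finite-volume distributions, for all boundary conditions at once, can be coupled so as to agree on most sites. In particular, an invariant Gibbs measure of the Ising or Potts model on $\Z^d$ is finitarily isomorphic to a Bernoulli shift if and only if the Gibbs measure is unique. This includes the critical Ising model. The main tool is an exact and finitary analogue of the countable sub-additivity of Rokhlin entropy.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a countably infinite group and let $A$ be a finite set. The group acts on $A^G$ by $(g \cdot x)_h = x_{g^{-1}h}$. An equivariant measure-preserving map $\phi : (A^G, \mu) \rightarrow (L^G, \nu)$ is \emph{finitary} if its restriction to some conull set is continuous. In other words, each coordinate of $\phi(x)$ can almost surely be read from finitely many coordinates of $x$. A \emph{finitary isomorphism} is an isomorphism which is finitary in both directions. A \emph{Bernoulli shift} is a product measure $(L^G, \lambda^G)$, and in this paper its base $L$ is always finite. Our starting point is the following theorem.

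\begin{thm}[Keane--Smorodinsky \cite{KS1,KS2}] \label{intro:ks}
Let $G = \Z$.
\begin{enumerate}
\item[\rm (i)] Bernoulli shifts of equal entropy are finitarily isomorphic.
\item[\rm (ii)] Every mixing finite-state Markov chain is finitarily isomorphic to a Bernoulli shift.
\end{enumerate}
\end{thm}

Seward extended clause (i) to every countably infinite group \cite{S22}. We are concerned with clause (ii). An invariant measure $\mu$ on $A^G$ is a \emph{Markov random field} if there is a finite symmetric set $S \ni 1_G$ such that, for every finite $\Lambda \subseteq G$, the conditional law of $x \res \Lambda$ given $x \res (G \setminus \Lambda)$ depends only on the restriction $\eta$ of $x$ to $\partial \Lambda = \Lambda S \setminus \Lambda$. We denote this law by $\mu_\Lambda^\eta$. It is defined for every \emph{admissible} $\eta \in A^{\partial \Lambda}$, meaning every $\eta$ of positive probability. Hard constraints are allowed.

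Over $\Z^d$ with $d \geq 2$, mixing is not enough for clause (ii). Ornstein and Weiss showed that the plus state of the Ising model is isomorphic to a Bernoulli shift at every temperature (see \cite{Ad92}), but van den Berg and Steif showed that it is a finitary factor of an i.i.d.\ process only when the Gibbs measure is unique \cite{BS99}. They also constructed a finitary factor map in the case of uniqueness. Such maps were later constructed for high-noise fields \cite{HS00}, for fields with exponential weak spatial mixing \cite{Sp20}, and for Potts models \cite{HSp22}. Meyerovitch and Spinka proved that the source can always be taken to have entropy arbitrarily close to that of the target \cite{MS24}. In the opposite direction, del Junco constructed finitary codes from Markov random fields onto Bernoulli shifts of smaller entropy \cite{dJ80}.

None of these maps is invertible. Nor does invertibility follow from a general principle, since Gabor found a finitary factor of an i.i.d.\ process which is not finitarily isomorphic to one \cite{Ga}. As far as we know, the finitary isomorphism problem has remained open in every dimension $d \geq 2$, even for the Ising model at small $\beta > 0$. We solve it for the Ising and Potts models at all temperatures, and for a general class of fields which we now describe.

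A \emph{grand coupling} on a finite set $\Lambda$ is a random function $f$ which assigns to each admissible $\eta \in A^{\partial \Lambda}$ a configuration $f(\eta) \in A^\Lambda$ with law $\mu_\Lambda^\eta$. A site $v \in \Lambda$ \emph{coalesces} if $f(\eta)_v$ does not depend on $\eta$. Let $c(\Lambda)$ be the minimum, over grand couplings, of the expected number of sites which do not coalesce. For amenable $G$, we call $\mu$ \emph{coalescent} if $c(F_n) / |F_n| \rightarrow 0$ for every right F{\o}lner sequence $(F_n)$.

\begin{thm} \label{intro:main}
Let $G$ be a countably infinite amenable group and let $\mu$ be a coalescent Markov random field on $A^G$. Assume that no two distinct coordinates are equal almost surely. Then $(A^G, \mu)$ is finitarily isomorphic to every Bernoulli shift of the same entropy.
\end{thm}

When $G$ is torsion-free, the assumption on coordinates only excludes point masses. No rate of convergence is required, so the theorem also applies at critical points.

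\begin{cor} \label{intro:ising}
Consider on $\Z^d$ the ferromagnetic nearest-neighbor Ising model with any external field, or the ferromagnetic $q$-state Potts model with no external field. An invariant Gibbs measure is finitarily isomorphic to a Bernoulli shift if and only if it is the only Gibbs measure. In particular, for $d \geq 2$ the plus state of the zero-field Ising model is finitarily isomorphic to a Bernoulli shift if and only if $\beta \leq \beta_c$.
\end{cor}

The positive statement for the Ising model is a case of the next result. A real-valued invariant finite-range potential on $\{1, \ldots, q\}^G$, $q \geq 2$, is \emph{attractive} if the conditional law of each coordinate is stochastically increasing in the other coordinates.

\begin{cor} \label{intro:attr}
Let $G$ be a countably infinite amenable group. If an attractive potential has a unique Gibbs measure, then that measure is finitarily isomorphic to a Bernoulli shift.
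\end{cor}

Monotonicity can be replaced by a polynomial rate of mixing. A Markov random field on $\Z^d$ has \emph{weak spatial mixing with rate $\rho$}, where $\rho$ is non-increasing, if for all finite $U \subseteq \Lambda$ and all admissible $\eta, \eta'$, the marginals of $\mu_\Lambda^\eta$ and $\mu_\Lambda^{\eta'}$ on $U$ are within $|U| \cdot \rho(\mathrm{dist}(U, \Z^d \setminus \Lambda))$ in total variation.

\begin{cor} \label{intro:wsm}
Every Markov random field on $\Z^d$ having weak spatial mixing with rate $\rho(n) = o(n^{1-d})$ is finitarily isomorphic to a Bernoulli shift.
\end{cor}

Our method has a parallel in the theory of Rokhlin entropy. A central idea in the work of Alpeev and Seward \cite{AS}, which builds on \cite{S14}, is that information of small conditional entropy can be rewritten on a set of small measure \cite[Thm.~4.1]{AS}. The rewriting moves information along orbits by maps which are \emph{expressible} in terms of what is already known \cite[Sec.~8]{AS}. It follows that countably many layers of information cost no more than the sum of their conditional entropies \cite[Cor.~4.6]{AS}. We show that when each layer is conditionally independent over the earlier ones, the rewriting can be done without loss and finitarily. Such a \emph{tower} of layers is then equivalent to a single finite-valued i.i.d.\ process (Theorem \ref{thm:tower}). Here we use Theorem \ref{intro:ks}(i) along the orbits of an expressible map, a device due to Bowen \cite{B12} and, in finitary form, to Seward \cite{S22}.

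We apply this in two directions. First we sample the field by coupling from the past \cite{PW96}, using blocks of growing size as in \cite{Sp20}, and we record only which values have been settled at each scale, in the spirit of \cite{MS24}. This record is a tower, so it is Bernoulli. The new observation is that, by the Markov property, it is also a tower \emph{over the field}, of arbitrarily small entropy. Hence the product of the field with a small Bernoulli shift is finitarily Bernoulli. To remove the small factor we use markers, as in \cite{KS1}, to cut holes in the field, and we carry out the sampling for the field with its holes erased. The contents of the holes then supply the small Bernoulli factor.

We obtain no bounds on coding radii. At $\beta_c$ the expected coding volume must in fact be infinite \cite{BS99}. We also do not decide whether every Markov random field which is a finitary factor of an i.i.d.\ process is finitarily isomorphic to one.

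\section{Finitary algebras}

In this section and the next, $G$ is any countably infinite group acting by measure-preserving maps on a standard probability space $(\Omega, \bP)$. We ignore null sets, and logarithms are in base $2$. For a function $w$ on $\Omega$ we put $w_g(\omega) = w(g^{-1} \cdot \omega)$, and we also write $w$ for the process $(w_g)_{g \in G}$. We call $w$ \emph{i.i.d.} if the $w_g$ are independent.

Given a countable collection of sets, form the $G$-invariant algebra which it generates. The sets $B$ for which both $B$ and $\Omega \setminus B$ are countable unions of members of this algebra form a larger $G$-invariant algebra. We call it the \emph{finitary algebra} generated by the collection. Repeating the construction adds nothing new. A countably-valued function is \emph{$\cA$-finitary} if its level sets lie in the finitary algebra $\cA$. For this it suffices that each level set be a countable union of members of $\cA$. We write $\gen{w}$ for the finitary algebra generated by the level sets of $w$, and $\vee$ for the finitary algebra generated by a finite or countable union. We abbreviate $\cA \vee \gen{w}$ to $\cA \vee w$.

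An \emph{isomorphism} of finitary algebras is a measure-preserving equivariant isomorphism of the $\sigma$-algebras they generate which carries one finitary algebra onto the other. For the algebras generated by the coordinates of two shifts, this is the same as a finitary isomorphism. Conditioning on $\cA$ means conditioning on the $\sigma$-algebra it generates, and $\cA$ is \emph{free} or \emph{ergodic} if the associated factor is.

The following is the finitary version of \cite[Def.~8.1]{AS}. A bijection $\theta : B \rightarrow B'$ between members of $\cA$ is \emph{$\cA$-expressible} if $B$ has a countable partition into members of $\cA$ on each of which $\theta$ agrees with an element of $G$. Inverses and compositions of such maps are again $\cA$-expressible. If $\cB \supseteq \cA$ is a finitary algebra, then $\theta$ carries members of $\cB$ to members of $\cB$.

\begin{lem} \label{lem:cut}
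Let $\cA$ be a free ergodic finitary algebra and let $B \in \cA$ be non-null.
\begin{enumerate}
\item[\rm (i)] If $\bP(B) = \sum_i s_i$ with $s_i \geq 0$, then $B$ has a partition into sets $B_i \in \cA$ with $\bP(B_i) = s_i$.
\item[\rm (ii)] If $B' \in \cA$ and $\bP(B') = \bP(B)$, then there is an $\cA$-expressible bijection $B \rightarrow B'$.
\item[\rm (iii)] There is an $\cA$-expressible bijection $T : B \rightarrow B$ with infinite orbits.
\end{enumerate}
\end{lem}

\begin{proof}
(i). The factor associated to $\cA$ has no atoms, and $\cA$ is dense in its measure algebra. So every non-null member of $\cA$ splits into two members, each having at least a third of its measure. Given $0 < s < \bP(B)$, repeated splitting produces partitions $B = L_n \sqcup U_n \sqcup R_n$ into members of $\cA$, with $L_n$ and $R_n$ increasing, $\bP(L_n) \leq s \leq \bP(L_n \cup U_n)$, and $\bP(U_n) \rightarrow 0$. The sets $\bigcup_n L_n$ and $\bigcup_n R_n$ partition $B$. Hence both lie in $\cA$, and the first has measure $s$. Now cut off the sets $B_i$ one at a time.

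(ii). Enumerate $G$ as $g_1, g_2, \ldots$. At step $n$, match by $g_n$ all unmatched points of $B$ which $g_n$ sends to unmatched points of $B'$. The sets which are never matched have equal measure, and no translate of one meets the other. By ergodicity they are null.

(iii). Suppose that $B$ has been partitioned into $2^n$ levels in $\cA$ and that $T$ maps each level, except the top one, expressibly onto the next. Halve the bottom level using (i) and carry the cut upward by $T$. Then use (ii) to map the top of the first half onto the bottom of the second. This gives $2^{n+1}$ levels. In the limit $T$ and $T^{-1}$ are defined almost everywhere.
\end{proof}

We will need a finitary form of hyperfiniteness. Let $y$ be a non-constant finite-valued i.i.d.\ function. A \emph{tiling} is a random partition of $G$ into finite \emph{cells}, depending equivariantly on $y$, such that the cell containing $1_G$ is a $\gen{y}$-finitary function with finitely many values. We give each cell a \emph{root}, namely the element $v$ for which $v^{-1} \cdot y$ is lexicographically least with respect to a fixed enumeration of $G$. The root is also $\gen{y}$-finitary. By mass transport, the probability that $1_G$ has a given equivariantly defined property equals the expected fraction of the sites in its cell which have that property.

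\begin{lem} \label{lem:tiling}
Assume that $G$ is amenable. For every tiling $\cC$, finite $F \subseteq G$, and $\epsilon > 0$, there is a tiling $\cC'$ coarser than $\cC$ such that, with probability at least $1 - \epsilon$, the $\cC'$-cell of $1_G$ contains $F$.
\end{lem}

\begin{proof}
Assume $1_G \in F$, and let $D$ be a finite set containing every possible $\cC$-cell of $1_G$. The orbit relation of the shift is hyperfinite \cite{OW80}. So there is a partition of $G$ into finite cells, depending measurably and equivariantly on $y$, whose cell $\kappa$ at $1_G$ contains $FD$ with probability greater than $1 - \epsilon / 2$. Approximate $\kappa$ in probability by a finite-valued $\gen{y}$-finitary function $\kappa'$ with $1_G \in \kappa'$. Let each site $v$ propose the cell $v \kappa'_v$. Accept a proposed cell if all of its members propose it, and make the remaining sites singletons. This is a tiling. If the approximation is good enough, then its cell at $1_G$ equals $\kappa$ with probability greater than $1 - \epsilon / 2$. Obtain $\cC'$ by merging those cells of $\cC$ which lie in a common cell of this tiling.
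\end{proof}

\section{Recoding towers}

Here we prove the exact analogue of sub-additivity mentioned in the introduction.

\begin{defn}
A function $w$ is a \emph{layer} over a finitary algebra $\cA$ if the $w_g$, $g \in G$, are conditionally independent given $\cA$, and there are a countable partition of $\Omega$ into sets $B_i \in \cA$ and finitely supported distributions $p_i$ such that the conditional law of $w$ is $p_i$ on $B_i$. We say that $\cB$ is a \emph{tower} over $\cA$ if $\cB = \bigvee_n \cA_n$, where $\cA_0 = \cA$, $\cA_n = \cA_{n-1} \vee w^n$, and $w^n$ is a layer over $\cA_{n-1}$. The \emph{entropy} of the tower is $\sum_n \sH(w^n \given \cA_{n-1})$.
\end{defn}

\begin{thm} \label{thm:tower}
Let $\cA$ be a free ergodic finitary algebra and let $\cB$ be a tower over $\cA$ of entropy $s < \infty$. For every finite probability space $(L, \lambda)$ with $\sH(\lambda) = s$, there is an i.i.d.\ function $z : \Omega \rightarrow L$ with law $\lambda$ such that the process $z$ is independent of $\cA$ and $\cB = \cA \vee z$.
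\end{thm}

We begin with the simplest layers. A \emph{column} over $\cA$ is a layer whose conditional law is a fixed distribution $p$ on a set $B \in \cA$, and which takes a blank value off $B$. We call $B$ its \emph{base}, $\bP(B)$ its \emph{width}, and $\sH(p)$ its \emph{height}. Two extensions of $\cA$ are \emph{isomorphic over $\cA$} if there is an isomorphism between them which is the identity on $\cA$.

\begin{lem} \label{lem:col}
Let $\cA$ be free and ergodic. Up to isomorphism over $\cA$, the extension generated by a column depends only on the product of its width and its height.
\end{lem}

\begin{proof}
A column of width or height zero adds nothing to $\cA$, so consider a column $w$ with base $B$ and law $p$, of positive width and height. If $\theta : B' \rightarrow B$ is $\cA$-expressible, then $w \circ \theta$, extended by blanks, is a column with base $B'$ which generates the same extension. By Lemma \ref{lem:cut}(ii), the base matters only through its measure.

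Next let $\sH(p') = \sH(p)$, let $\phi$ be a finitary isomorphism from $p^\Z$ to $(p')^\Z$, and take $T : B \rightarrow B$ from Lemma \ref{lem:cut}(iii). For $\omega \in B$ put
$$w'(\omega) = \phi \big( (w(T^n \omega))_{n \in \Z} \big)_0.$$
As $\cA$ is free and $T$ is $\cA$-expressible, given $\cA$ the values of $w$ along each $T$-orbit have law $p^\Z$, and distinct $T$-orbits in one $G$-orbit carry independent values. So $w'$ is a column with law $p'$. It is $(\cA \vee w)$-finitary, and $\phi^{-1}$ shows that $w$ is $(\cA \vee w')$-finitary.

We may therefore write $\Col(a, h)$ for the isomorphism class of a column of width $a$ and height $h$. Let $\oplus$ denote the relatively independent product over $\cA$ of finitely or countably many extensions, equipped with the join of their finitary algebras. Cutting the base by Lemma \ref{lem:cut}(i), and taking $p$ to be a product distribution, give respectively
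\begin{equation} \label{eqn:add}
\Col \Big( \sum_i a_i, h \Big) \cong \bigoplus_i \Col(a_i, h), \qquad \Col(a, h + h') \cong \Col(a, h) \oplus \Col(a, h').
\end{equation}
The first identity holds for countable sums, because each point lies in exactly one piece of the base and that piece is an $\cA$-finitary function of the point.

Now suppose that $a h = a' h'$, and consider rectangles of dimensions $a \times h$ and $a' \times h'$. If they are congruent, stop. Otherwise, say $a < a'$ and $h > h'$. Remove an $a \times h'$ rectangle from the bottom of the first and from the left of the second. The two remainders have equal area, so we can repeat. The widths of the remainders follow the subtractive Euclidean algorithm, so either the process stops or both widths tend to $0$. We obtain rectangles $a_n \times h_n$ which tile both of the original ones.

In either tiling, the bottom edge is divided, up to a null set, into countably many intervals $J$ such that the strip above $J$ crosses only finitely many of the small rectangles, each along the whole of $J$. Use (\ref{eqn:add}) to cut first into strips and then to cut each strip finitely many times. After regrouping by the first identity in (\ref{eqn:add}), we get
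$$\Col(a, h) \cong \bigoplus_n \Col(a_n, h_n) \cong \Col(a', h'). \qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tower}]
We may assume $s > 0$. Put $s_n = \sH(w^n \given \cA_{n-1})$ and fix an integer $k \geq s$. By Lemma \ref{lem:cut}(i), there is a set $B \in \cA$ of measure $s / k$ with a partition into sets $B_n \in \cA$ of measure $s_n / k$.

Each $\cA_n$ is free. It is also ergodic, since by induction it is a factor of the product of an ergodic action with an i.i.d.\ process. Cutting $w^n$ according to its conditional law expresses $\cA_n$ over $\cA_{n-1}$ as $\bigoplus_i \Col(a_i, h_i)$, where $\sum_i a_i h_i = s_n$. By Lemma \ref{lem:col} and (\ref{eqn:add}), this is isomorphic over $\cA_{n-1}$ to
$$\bigoplus_i \Col(a_i h_i / k, k) \cong \Col(s_n / k, k).$$
So $\cA_n = \cA_{n-1} \vee u^n$, where $u^n$ is a column over $\cA_{n-1}$ with base $B_n$ and with the uniform law on $2^k$ symbols.

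The bases $B_n$ lie in $\cA$, so all of the variables $u^n_g$ are conditionally independent given $\cA$. Hence the function $u$ which equals $u^n$ on $B_n$ is a column over $\cA$ with base $B$, and $\cA \vee u = \cB$. Finally, $\Col(s / k, k) \cong \Col(1, s)$, and a column of width $1$ is an i.i.d.\ process independent of $\cA$.
\end{proof}

\section{Holes}

From now on $G$ is amenable, $\mu$ is a Markov random field on $A^G$, and $x$ has law $\mu$. Call finite sets $\Lambda_i$ \emph{separated} if $\Lambda_i S \cap \Lambda_j = \varnothing$ for $i \neq j$. For a countable separated family, the Markov property implies that, given $x$ outside $\bigcup_i \Lambda_i$, the restrictions $x \res \Lambda_i$ are independent with laws $\mu_{\Lambda_i}^{x \res \partial \Lambda_i}$. We need the same statement for certain families which depend on $x$.

\begin{defn}
A \emph{perforation} consists of a finite set $K \ni 1_G$, an admissible $\eta \in A^{\partial K}$, and a continuous equivariant map $M$ from $A^G$ to the subsets of $G$ such that, for every $x \in A^G$:
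\begin{enumerate}
\item[\rm (i)] the \emph{holes} $gK$, $g \in M(x)$, are separated, and $x$ agrees with $g \cdot \eta$ on $g \partial K$ for each $g \in M(x)$;
\item[\rm (ii)] $M(\tilde{x}) = M(x)$ whenever $\tilde{x}$ agrees with $x$ outside $M(x) K$.
\end{enumerate}
The \emph{perforated field} $x' \in (A \sqcup K)^G$ is defined by $x'_{gk} = k$ for $g \in M(x)$ and $k \in K$, and by $x'_v = x_v$ for $v \notin M(x) K$.
\end{defn}

We allow $M$ to be always empty, in which case $x' = x$. By continuity there is a finite set $D \ni 1_G$ such that $x'_v$ is a function of $x \res vD$.

\begin{lem} \label{lem:holes}
Given $x'$, the contents of the holes are independent, and each has law $\mu_K^\eta$ up to translation. In particular, $\gen{x}$ is a tower over $\gen{x'}$ of entropy $\bP(1_G \in M(x)) \cdot \sH(\mu_K^\eta)$.
\end{lem}

\begin{proof}
Fix distinct $g_1, \ldots, g_m$, put $\Lambda = \bigcup_i g_i K$, and let $E$ be the event that every $g_i$ lies in $M(x)$. By (ii), the event $E$ and the value of $x'$ on $E$ depend only on $x \res (G \setminus \Lambda)$. On $E$, given $x \res (G \setminus \Lambda)$, the contents of the sets $g_i K$ are independent with the stated law, by (i). So this remains true given $x'$. The function which equals $x \res K$ when $1_G \in M(x)$, and is blank otherwise, is therefore a column over $\gen{x'}$. Together with $x'$ it generates $\gen{x}$.
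\end{proof}

\section{Extensions of small entropy}

In this section we show that the perforated field becomes finitarily Bernoulli once it is multiplied by a small Bernoulli shift.

\begin{prop} \label{prop:small}
Assume that $\mu$ is coalescent, and let $x'$ be the perforated field of any perforation. For every $\epsilon > 0$ there is a Bernoulli shift of entropy less than $\epsilon$ whose product with $x'$ is finitarily isomorphic to a Bernoulli shift.
\end{prop}

\begin{proof}
Choose a non-constant finite-valued i.i.d.\ process $y$ and numbers $\epsilon_n \in (0, 1/2)$, $n \geq 1$, with
$$\sH(y_{1_G}) + \sum_{n \geq 1} \sH(\epsilon_n, 1 - \epsilon_n) < \epsilon.$$
Note that $\sum_n \epsilon_n < \infty$. We will construct a finitary algebra $\cW$ which is a tower both over $\gen{y}$ and over $\gen{y} \vee x'$.

\emph{Step 1: block updates.} Put $R = S K^{-1} K$. For a finite set $C$ let $C^\circ = \{v \in C : vR \subseteq C\}$. Then $C^\circ S \subseteq C$, and every translate of $K$ which meets $C^\circ S$ is contained in $C$. For each finite set $C \ni 1_G$ fix a grand coupling on $C^\circ$ which attains $c(C^\circ)$.

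We will choose successively coarser tilings $\cC_0, \cC_1, \ldots$, where $\cC_0$ consists of singletons. Given $y$, attach to each $n \geq 1$ and each cell $C \in \cC_n$ an independent grand coupling $f_{n,C}$ on $C^\circ$. It is obtained by translating the root of $C$ to $1_G$, taking a copy of the fixed coupling, and translating back. Define the random map $F_n$ on $\supp(\mu)$ by replacing $u \res C^\circ$ with $f_{n,C}(u \res \partial C^\circ)$ for every $C \in \cC_n$. The sets $C^\circ$ are separated. So $F_n$ maps $\supp(\mu)$ into itself, and if $u$ has law $\mu$ and is independent of $(y, F_n)$, then $F_n(u)$ has law $\mu$ given $y$.

By consistency, there is a $G$-invariant joint law for $y$, the couplings, and configurations $x = x^0, x^1, x^2, \ldots$, in which $x^{n-1} = F_n(x^n)$, and $x^n$ has law $\mu$ and is independent of $y$ and of the couplings of levels at most $n$. In particular $x$ has law $\mu$ and is independent of $y$. Write $\Phi_n = F_1 \circ \cdots \circ F_n$, so that $x = \Phi_n(x^n)$.

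For $C \in \cC_n$, let $b_{n,C}$ be the collection of all couplings $f_{m,C'}$ with $m \leq n$ and $C' \subseteq C$. Since $(C')^\circ \subseteq C^\circ$, the map $\Phi_n$ changes $u \res C$ only on $C^\circ$, and the new values depend only on $b_{n,C}$ and $u \res C^\circ S$. Here and below we suppress the dependence on the arrangement of the cells and roots inside $C$. This arrangement is $\gen{y}$-finitary and has finitely many possibilities up to translation.

\emph{Step 2: settled sites.} Call $v$ \emph{$n$-settled} if $vD$ is contained in the $\cC_n$-cell of $v$ and $\Phi_n(u) \res vD$ is the same for all $u \in \supp(\mu)$. Put $\zeta^n_v = x'_v$ if $v$ is $n$-settled, and let $\zeta^n_v$ be blank otherwise. An $n$-settled site is $(n+1)$-settled. For $C \in \cC_n$, the restrictions $\zeta^1 \res C, \ldots, \zeta^n \res C$ are functions of $b_{n,C}$.

We claim that the tilings can be chosen so that
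\begin{equation} \label{eqn:settle}
\bP(1_G \text{ is not $n$-settled}) \leq \epsilon_n.
\end{equation}
Suppose that $\cC_{n-1}$ has been chosen, and let $D_{n-1}$ be a finite set containing all of its possible cells at $1_G$. Let $C$ be the $\cC_n$-cell of $1_G$, and let $q_n$ be the probability that $1_G$ is not a coalescing site of $f_{n,C}$. By mass transport,
$$q_n = \bE \left[ \frac{|C \setminus C^\circ| + c(C^\circ)}{|C|} \right].$$
By Lemma \ref{lem:tiling} and mass transport, for any finite $F \ni 1_G$ we can make the expected fraction of sites $v \in C$ with $vFR \not\subseteq C$ as small as we like. Then, with high probability, $C^\circ$ fills most of $C$ and is nearly invariant under $F$. As $\mu$ is coalescent, $q_n$ can be made arbitrarily small.

If every site of $D D_{n-1}$ coalesces at level $n$, then $F_n(u)$ does not depend on $u$ on the $\cC_{n-1}$-cells which meet $D$. The remaining updates act inside those cells. So the probability in (\ref{eqn:settle}) is at most $\bP(D \not\subseteq C) + |D D_{n-1}| \, q_n$. This proves the claim.

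Put $\cW = \gen{y} \vee \bigvee_n \gen{\zeta^n}$. By (\ref{eqn:settle}), $\{x'_{1_G} = a\} = \bigcup_n \{\zeta^n_{1_G} = a\}$ for every symbol $a$. Therefore $\gen{x'} \subseteq \cW$. Let $w^n$ equal $\zeta^n \res C$ if $1_G$ is the root of its $\cC_n$-cell $C$, and let it be blank otherwise. Then $\gen{y} \vee w^n = \gen{y} \vee \zeta^n$.

\emph{Step 3: $\cW$ is a tower over $\gen{y}$.} Given $y$, the collections $b_{n,C}$, $C \in \cC_n$, are independent. Conditioning further on $\zeta^1, \ldots, \zeta^{n-1}$ conditions each of them separately. So the restrictions $\zeta^n \res C$ remain independent, and the law of each is determined by $\zeta^1 \res C, \ldots, \zeta^{n-1} \res C$. Thus $w^n$ is a layer over $\gen{y} \vee w^1 \vee \cdots \vee w^{n-1}$.

Bound the conditional entropy of $\zeta^n \res C$ by the sum over its sites and apply mass transport. For $n \geq 2$, the entropy of this layer is at most
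$$\sH(\zeta^n_{1_G} \given \zeta^{n-1}_{1_G}) \leq \epsilon_{n-1} \log(|A| + |K| + 1).$$
So the tower has finite entropy. By Theorem \ref{thm:tower}, $\cW$ is isomorphic to the finitary algebra of a Bernoulli shift.

\emph{Step 4: $\cW$ is a tower over $\gen{y} \vee x'$.} Fix $n$. Outside $\bigcup_{C \in \cC_n} C^\circ$ we have $x = x^n$. Condition on $y$ and on these values. By the Markov property, the pairs $(b_{n,C}, x^n \res C^\circ)$ are independent. Hence so are the pairs $(b_{n,C}, x \res C^\circ)$, and the law of each is determined by $x \res \partial C^\circ$. It follows that, given $y$ and all of $x$, the collections $b_{n,C}$ are independent, and the law of $b_{n,C}$ is determined by $x \res C^\circ S$.

Now condition only on $y$ and $x'$. By Lemma \ref{lem:holes}, $x$ is obtained by filling the holes independently. Every hole which meets $C^\circ S$ is contained in $C$. So the restrictions $x \res C^\circ S$, $C \in \cC_n$, are independent, and the law of each is determined by $x' \res C$. Therefore the collections $b_{n,C}$ are again independent, and the law of each is determined by $x' \res C$. As in Step 3, we conclude that $w^n$ is a layer over $\gen{y} \vee x' \vee w^1 \vee \cdots \vee w^{n-1}$.

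Given $x'$, the process $\zeta^n$ is determined by the set of $n$-settled sites. By (\ref{eqn:settle}) and mass transport, the entropy of this layer is at most $\sH(\epsilon_n, 1 - \epsilon_n)$.

The algebra $\gen{y} \vee x'$ is free because it contains $\gen{y}$, and it is ergodic because it is contained in $\cW$. By Theorem \ref{thm:tower}, $\cW = \gen{y} \vee x' \vee z$, where $z$ is a finite-valued i.i.d.\ process which is independent of $(y, x')$ and has entropy at most $\sum_n \sH(\epsilon_n, 1 - \epsilon_n)$. So $(y, z)$ is an i.i.d.\ process of entropy less than $\epsilon$ which is independent of $x'$ and which, together with $x'$, generates $\cW$. By Step 3 the proof is complete.
\end{proof}

Taking $M$ to be empty, we see that every coalescent field is a finitary factor of a Bernoulli shift, and in particular is mixing. If it is not a point mass, then the subgroup $\{g : x_g = x_{1_G} \text{ almost surely}\}$ is therefore finite. This justifies the remark on torsion-free groups following Theorem \ref{intro:main}.

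\section{The isomorphism theorem}

It remains to find a perforation whose holes carry positive entropy. This requires a pattern which rarely resembles its own translates.

\begin{lem} \label{lem:repeat}
Let $u$ be a finite-valued finitary factor of a Bernoulli shift, with $\bP(u_g \neq u_{1_G}) > 0$ for every $g \neq 1_G$. Then $\gamma = \inf_{g \neq 1_G} \bP(u_g \neq u_{1_G})$ is positive. Moreover, there is $\alpha > 0$ such that for each $m$, every sufficiently large finite $W \subseteq G$, and every $g \neq 1_G$,
$$\bP \big( |\{w \in W : u_{gw} \neq u_w\}| \leq m \big) \leq e^{-\alpha |W|}.$$
In particular, $\gen{u}$ is free.
\end{lem}

\begin{proof}
The marginal of $u$ is not a point mass, so by mixing $\bP(u_g \neq u_{1_G})$ has a positive limit as $g \rightarrow \infty$. Thus $\gamma > 0$. Let $z$ be the i.i.d.\ source. Choose a finite set $B$ such that, with probability at least $1 - \gamma / 4$, the pattern $z \res B$ determines $u_{1_G}$.

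Let $E_w$ be the event that $z \res wB$ determines $u_w$, that $z \res gwB$ determines $u_{gw}$, and that the two values differ. Then $\bP(E_w) \geq \gamma / 2$, and $E_w$ depends only on $z \res (wB \cup gwB)$. Each of the sets $wB \cup gwB$ meets at most $3|B|^2$ of them, itself included. So at least $|W| / (3|B|^2)$ of the events $E_w$, $w \in W$, are independent. The estimate follows from the Chernoff bound. Letting $W$ grow shows that $g^{-1} \cdot u \neq u$ almost surely.
\end{proof}

\begin{lem} \label{lem:marker}
Under the assumptions of Theorem \ref{intro:main}, there is a perforation such that $\bP(1_G \in M(x)) > 0$, $\sH(\mu_K^\eta) > 0$, and $\gen{x'}$ is free and ergodic.
\end{lem}

\begin{proof}
No coordinate of $x$ is almost surely constant. If every $\mu_\Lambda^\eta$ were a point mass, then no site could coalesce, and we would have $c(\Lambda) = |\Lambda|$ for all $\Lambda$. So we can fix $K \ni 1_G$ and $\eta$ with $\sH(\mu_K^\eta) > 0$.

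Let $W \supseteq KS$ be finite and let $\pi \in A^{W \setminus K}$ extend $\eta$. Call $g$ an \emph{occurrence} if $x_{gw} = \pi_w$ for all $w \in W \setminus K$. Let $Q(x)$ be the union of the sets $gK$ over all occurrences $g$. Call $g$ a \emph{near-occurrence} if $x_{gw} = \pi_w$ for all $w \in W \setminus K$ with $gw \notin Q(x)$. Every occurrence is a near-occurrence. Let $M(x)$ be the set of occurrences $g$ such that $gK \cap g'W = \varnothing$ for every near-occurrence $g' \neq g$.

The map $M$ is continuous and equivariant, and it satisfies clause (i) in the definition of a perforation. For clause (ii), let $\tilde{x}$ agree with $x$ outside $M(x)K \subseteq Q(x)$. If $g'$ is not a near-occurrence of $x$, then it has a mismatch outside $Q(x)$, and this mismatch is also present in $\tilde{x}$. If $g'$ is a near-occurrence of $x$, then $g'(W \setminus K)$ is disjoint from $M(x)K$. So $x$ and $\tilde{x}$ have the same occurrences. Hence $Q(\tilde{x}) = Q(x)$, the near-occurrences are the same, and $M(\tilde{x}) = M(x)$.

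Next we choose $W$ and $\pi$. Put $J = K W^{-1} W K^{-1}$, and let $E$ be the event that
$$|\{w \in W : x_{gw} \neq x_w\}| > 2|K| \quad \text{for every } g \in J \setminus \{1_G\}.$$
Lemma \ref{lem:repeat} applies to $x$, by Proposition \ref{prop:small}. Since $|J| \leq |K|^2 |W|^2$, we have $\bP(E) \rightarrow 1$ as $W$ increases to $G$. So for large $W$ there is a pattern $\pi$ extending $\eta$ such that $E \cap \{x \res (W \setminus K) = \pi\}$ has positive probability.

On this event $1_G$ is an occurrence, and every $g \in J \setminus \{1_G\}$ has more than $|K|$ mismatches with $\pi$. Suppose that $g' \neq 1_G$ and $K \cap g'W \neq \varnothing$. Then $g' \in J$, and every $g$ with $gK \cap g'W \neq \varnothing$ lies in $J$. So $Q(x) \cap g'W \subseteq K$. This set is too small to contain all of the mismatches of $g'$, so $g'$ is not a near-occurrence. Thus $1_G \in M(x)$.

Finally, $\mu$ has no atoms since $\gen{x}$ is free. By compactness, the largest probability of a pattern on $W \setminus K$ tends to $0$ as $W$ increases to $G$. So we may assume that $1_G$ lies in a hole with probability less than $\gamma / 2$, where $\gamma$ is the constant of Lemma \ref{lem:repeat} for $x$. Then $\bP(x'_g \neq x'_{1_G}) > 0$ for all $g \neq 1_G$. As $x'$ is a finitary factor of a Bernoulli shift, it is ergodic, and it is free by Lemma \ref{lem:repeat}.
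\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:main}]
Take the perforation given by Lemma \ref{lem:marker}. By Lemma \ref{lem:holes}, $\gen{x}$ is a tower over the free ergodic algebra $\gen{x'}$, of some entropy $\delta > 0$. By Proposition \ref{prop:small}, there is a finite probability space $(L_1, \lambda_1)$ with $\sH(\lambda_1) < \delta$ such that the product of $x'$ with $(L_1^G, \lambda_1^G)$ is finitarily isomorphic to a Bernoulli shift $(L^G, \lambda^G)$. Choose a finite $(L_2, \lambda_2)$ with $\sH(\lambda_2) = \delta - \sH(\lambda_1)$. Apply Theorem \ref{thm:tower} to $\gen{x'} \subseteq \gen{x}$ with the distribution $\lambda_1 \times \lambda_2$. We obtain finitary isomorphisms
$$(A^G, \mu) \cong x' \times (L_1^G, \lambda_1^G) \times (L_2^G, \lambda_2^G) \cong \big( (L \times L_2)^G, (\lambda \times \lambda_2)^G \big).$$
The last shift has the same Kolmogorov--Sinai entropy as $\mu$. By \cite{S22}, it is finitarily isomorphic to every Bernoulli shift of that entropy.
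\end{proof}

\section{Coalescent fields}

We finish by verifying coalescence in the three settings of the introduction. The couplings used for the first two are standard, and we refer to \cite{GHM01,Gr06} for the comparison inequalities. In those two settings the measure has full support, so the assumption on coordinates in Theorem \ref{intro:main} holds.

\begin{proof}[Proof of Corollary \ref{intro:attr}]
By Holley's theorem, $\mu_\Lambda^\eta$ is stochastically increasing in $\eta$ for every finite $\Lambda$. Sample the sites of $\Lambda$ one at a time from their conditional laws, using the same uniform variables for all $\eta$. This gives a grand coupling $f$ which is increasing in $\eta$. Let $\eta^+$ and $\eta^-$ be the largest and smallest boundary conditions. The probability that $v$ does not coalesce is at most $\bE[f(\eta^+)_v] - \bE[f(\eta^-)_v]$. This quantity decreases as $\Lambda$ grows, and by uniqueness it tends to $0$ as $\Lambda$ increases to $G$. So for each $\epsilon > 0$ there is a finite $B$ such that it is less than $\epsilon$ whenever $vB \subseteq \Lambda$. Hence $\mu$ is coalescent.
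\end{proof}

\begin{proof}[Proof of Corollary \ref{intro:ising}]
Suppose that the Gibbs measure is unique. The Ising model is attractive, so we only need to treat the Potts model. For finite $\Lambda$, let $\varphi$ be the associated wired random-cluster measure on the edges which meet $\Lambda$. Let $\varphi^\eta$ be $\varphi$ conditioned on the decreasing event that no two boundary sites with different $\eta$-colors are joined. To sample $\mu_\Lambda^\eta$, one samples $\varphi^\eta$, gives each cluster meeting $\partial \Lambda$ its boundary color, and colors the other clusters uniformly and independently.

Sample $\omega \sim \varphi$ and all of the $\omega^\eta \sim \varphi^\eta$ one edge at a time with common uniform variables. At each step choose an unexplored edge which touches the part of the $\omega$-cluster of $\partial \Lambda$ found so far. By the FKG inequality and the monotonicity of the conditional laws of $\varphi$, we have $\omega^\eta \leq \omega$ on the explored edges. When the exploration stops, let $\Lambda'$ be the set of sites not joined to $\partial \Lambda$ in $\omega$. All edges leaving $\Lambda'$ are closed in every $\omega^\eta$, and the edges inside $\Lambda'$ have the free random-cluster law for every $\eta$. Using a common sample and common colors there, all sites of $\Lambda'$ coalesce. Thus
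$$c(\Lambda) \leq \sum_{v \in \Lambda} \varphi(v \leftrightarrow \partial \Lambda).$$
Uniqueness implies that the infinite-volume wired measure has no infinite cluster. So the sum is $o(|\Lambda|)$ along F{\o}lner sequences, and Theorem \ref{intro:main} applies.

If the Gibbs measure is not unique, then constant boundary conditions produce two distinct ergodic invariant Gibbs measures. Van den Berg and Steif proved that a fully supported ergodic nearest-neighbor Markov random field on $\Z^d$ is not a finitary factor of an i.i.d.\ process if a different ergodic field has the same conditional probabilities \cite[Thm.~2.1]{BS99}. So no invariant Gibbs measure is finitarily isomorphic to a Bernoulli shift. The final statement holds because, for $d \geq 2$, the zero-field Ising model has a unique Gibbs measure exactly when $\beta \leq \beta_c$ (see \cite{ADS15} and the references there).
\end{proof}

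The last proof uses the fact that, for Markov fields, weak mixing gives bounds on ratios of probabilities. This was observed by Alexander \cite{Al98}. We only need a lower bound.

\begin{proof}[Proof of Corollary \ref{intro:wsm}]
A point mass is a Bernoulli shift with a one-point base, so assume that $\mu$ is not a point mass. We may take $S = [-r, r]^d$. Fix $\delta > 0$, put $\ell = \lceil \delta n \rceil$, and let
$$\Delta = [-n, n]^d, \qquad \Gamma = \partial [-n - \ell, n + \ell]^d, \qquad \Lambda = [-n - 2\ell, n + 2\ell]^d.$$
Put $\epsilon_n = |\Gamma| \cdot \rho(\ell - r)$, and note that $\epsilon_n \rightarrow 0$. Let $\sigma \in A^\Delta$ and $\eta \in A^{\partial \Lambda}$ have positive probability. Let $\nu$ be the law of $x \res \Gamma$, and let $f_\sigma$ and $f_\eta$ be the densities with respect to $\nu$ of its conditional laws given $\sigma$ and given $\eta$.

Weak spatial mixing for $\Gamma \subseteq \Lambda \setminus \Delta$, averaged over boundary conditions, shows that both conditional laws are within $\epsilon_n$ of $\nu$ in total variation. Also, $x \res \Delta$ and $x \res \partial \Lambda$ are conditionally independent given $x \res \Gamma$. So for large $n$
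$$\frac{\mu(\sigma \given \eta)}{\mu(\sigma)} = \int f_\sigma f_\eta \ d \nu \geq \left( \int \min(f_\sigma, f_\eta, 1) \ d \nu \right)^2 \geq (1 - 2 \epsilon_n)^2.$$
Thus there is a grand coupling on $\Lambda$ in which all of $\Delta$ coalesces with probability at least $1 - 4 \epsilon_n$. Taking $\delta$ small and then $n$ large, we find arbitrarily large cubes $\Lambda$ with $c(\Lambda) / |\Lambda|$ arbitrarily small.

Any sufficiently invariant finite set $F$ is mostly covered by separated translates $\Lambda_i \subseteq F$ of such a cube. Start with any grand coupling on $F$, and resample each $\Lambda_i$ using an independent optimal grand coupling. This shows that
$$c(F) \leq \sum_i c(\Lambda_i) + \Big| F \setminus \bigcup_i \Lambda_i \Big|.$$
Hence $\mu$ is coalescent. As $\Z^d$ is torsion-free, Theorem \ref{intro:main} applies.
\end{proof}

\end{document}
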